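\documentclass[11pt]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Fb}{\overline F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\fib}{\mathsf F}
\newcommand{\bP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title{Sharp $L^2$ restriction estimates for all hypersurfaces over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V\subset F^d$ be a hypersurface of bounded degree over a prime field, and let $k$ be the largest dimension of an affine subspace contained in $V$. We prove that the Fourier extension operator for $V$ is bounded from $L^2$ to $L^r$ exactly when $r\ge \frac{2(d-k)}{d-k-1}$. No assumption is made on the curvature or the singularities of $V$. If $V$ contains no line, this gives the whole range predicted by Mockenhaupt and Tao. The proof combines a weighted $L^2$ estimate, obtained from an inequality for algebraic cycles, with Stepanov's method.
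\end{abstract}

\maketitle

\section{Introduction}

The restriction problem asks how strongly a function can concentrate when its Fourier transform lives on a hypersurface. Mockenhaupt and Tao \cite{MT04} posed it over a finite field $F$. For $V\subset F^d$ and $f:V\to\mathbb C$, put
$$(fd\sigma)^\vee(x)=\frac1{|V|}\sum_{\xi\in V}f(\xi)e(x\cdot\xi),$$
and let $R^*(p\to r)$ be the least constant in
$$\|(fd\sigma)^\vee\|_{L^r(F^d)}\le R^*(p\to r)\|f\|_{L^p(V,d\sigma)}.$$
One seeks the pairs $(p,r)$ for which this constant stays bounded as $|F|$ grows. Suppose that $|V|\sim|F|^{d-1}$ and that $V$ contains an affine subspace of dimension $k$. It is shown in \cite{MT04} that boundedness requires
\begin{equation}\label{nec}
r\ge\frac{2d}{d-1}\qquad\mbox{and}\qquad r\ge\frac{p(d-k)}{(p-1)(d-k-1)}.
\end{equation}
The basic question is whether subspaces are the only obstruction.

Work on this question has concentrated on quadrics. The Stein--Tomas argument gives $R^*(2\to\frac{2d+2}{d-1})\lesssim1$ for the paraboloid, which is sharp only when $k=\frac{d-1}2$. Iosevich, Koh and Lewko \cite{IKL} obtained the sharp $L^2$ estimate for the paraboloid in even dimensions $d\ge8$, and Lewko \cite{Le26a} added the endpoint for $d=6$. Pham and Xue \cite{PX} proved the sharp $L^2$ estimate for spheres of nonzero radius in all even dimensions. For the paraboloid in $F^3$ with $-1$ a nonsquare the conjectured range is $r\ge3$. The best published range over prime fields is $r>10/3$, due to Lewko \cite{Le26b} and to Miao and Xie \cite{MX}. We refer to \cite{IKL,Le26a} for the earlier history. These proofs use the quadratic equation, through Gauss sums and additive energy.

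Here we answer the question for $p\le2$ and for every hypersurface over a prime field.

\begin{theorem}\label{main}
Let $F$ be a prime field, and let $V\subset F^d$ be the zero set of a nonzero polynomial of degree at most $D$, with $|V|\ge c|F|^{d-1}$. Let $k\le d-2$ be the largest dimension of an affine subspace contained in $V$. Then
$$R^*\Big(2\to\frac{2(d-k)}{d-k-1}\Big)\lesssim1,$$
with a constant depending only on $d$, $D$ and $c$. Consequently, for $1\le p\le 2$ the conditions \eqref{nec} are necessary and sufficient for $R^*(p\to r)\lesssim1$.
\end{theorem}

If $k=d-1$, then \eqref{nec} allows only $r=\infty$ and there is nothing to prove. If $k=0$, the exponent in the theorem is $\frac{2d}{d-1}$, and H\"older's inequality on $V$ gives the following.

\begin{corollary}\label{nolines}
If the hypersurface in Theorem \ref{main} contains no line, then for all $1\le p,r\le\infty$ we have $R^*(p\to r)\lesssim1$ if and only if \eqref{nec} holds with $k=0$.
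\end{corollary}

The corollary applies to a general hypersurface of degree at least $2d-2$, and it includes $R^*(2\to3)\lesssim1$ for the paraboloid in $F^3$ when $-1$ is not a square. For such prime fields and $d\equiv3\pmod4$, Theorem \ref{main} gives the sharp exponent $\frac{2d+6}{d+1}$ for the paraboloid. We do not determine the range $p>2$ when $V$ contains lines, and we do not treat extension fields.

There are two main ingredients. The first, Lemma \ref{weighted}, says that a function with spectrum in $V$ has at most a fraction $KD/|F|$ of its mass on the zeros of a system of polynomials of degree $K$, unless some such function is supported there. We deduce it from an inequality of Hodge--Riemann type, which we prove in Section \ref{sec:HR}. The second, Lemma \ref{structure}, is special to prime fields. It reduces the study of those exactly supported functions to supports of bounded degree, where they can be traced back to affine subspaces of $V$.

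\subsection{Discrete Fourier analysis}
From now on $q=|F|$ is prime, $\Fb$ is an algebraic closure of $F$, and $e(\cdot)$ is a nontrivial additive character. The theorem is trivial for bounded $q$, so we assume that $q$ is large. We use counting measure on $F^d$, and $d\sigma$ is normalized counting measure on $V$. A function $u:F^d\to\mathbb C$ has \emph{spectrum in $V$} if $u(x)=\sum_{\xi\in V}f(\xi)e(x\cdot\xi)$ for some $f$. By Parseval's theorem,
\begin{equation}\label{parseval}
\|u\|_2^2=q^d\sum_{\xi\in V}|f(\xi)|^2 .
\end{equation}
For $X\subset F^d$, let $W(X)$ be the space of functions with spectrum in $V$ and support in $X$. Varieties are taken over $\Fb$, and $Z(F)$ is the set of $F$-points of $Z$. We write $g_{\rm top}$ for the homogeneous part of highest degree of a polynomial $g$.

\section{Restriction estimates from a weighted estimate}

We first state the two ingredients. They are proved in Sections \ref{sec:weighted} and \ref{sec:structure}.

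\begin{lemma}\label{weighted}
Let $V\subset F^d$ be the zero set of a nonconstant polynomial $h$ of degree at most $D$, and let $u$ have spectrum in $V$. Let $X\subset F^d$ be the common zero set of a nonempty family $\cG$ of nonzero polynomials over $F$ of degree at most $K<q$. Suppose that every $g\in\cG$ vanishes to order at least $m(x)\ge1$ at each $x\in X$. Assume that either
\begin{enumerate}
\item[(a)] $W(X)=0$, or
\item[(b)] $\cG=\{g\}$, $\deg g\ge2$, and $g_{\rm top}(\nabla h(\xi))\ne0$ for every $\xi$ in the spectrum of $u$.
\end{enumerate}
Then
$$\sum_{x\in X}m(x)|u(x)|^2\le\frac{KD}{q}\|u\|_2^2.$$
\end{lemma}

\begin{lemma}\label{structure}
Put $\tau=\frac1{4d+4}$. For every $\eta>0$ there are $0<\eps<\eta$ and $\Delta_0$ such that the following holds for all large primes $q$. Let $\nu$ be a probability measure on $F^d$. Suppose that the zero set of every polynomial over $\Fb$ of degree at most $\eta q$ has measure either $1$ or less than $\tau$. Then there is a geometrically irreducible variety $Z$, defined over $F$, with $\deg Z\le\Delta_0$ and $\nu(Z)\ge\tau$. Moreover, every polynomial of degree at most $\eps q$ that vanishes on the support of $\nu$ vanishes on $Z$.
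\end{lemma}

For the rest of this section $V$, $D$ and $k$ are as in Theorem \ref{main}. The affine subspaces enter through the next lemma.

\begin{lemma}\label{bounded}
Let $Z$ be a variety defined over $F$, of dimension $j<d-k$ and degree at most $\Delta_0$. If $u$ has spectrum in $V$, then $\sum_{x\in Z(F)}|u(x)|^2\lesssim q^{-1}\|u\|_2^2$, with a constant depending on $d$, $D$ and $\Delta_0$.
\end{lemma}

\begin{proof}
We prove this for $u$ with spectrum in $V'(F)$, where $V'$ is any subvariety of bounded degree of the hypersurface defining $V$. We use induction on $\dim V'$. The $F$-points of a component not defined over $F$ lie in its intersection with a conjugate. By the triangle inequality, we may therefore assume that $V'$ is geometrically irreducible and defined over $F$.

Let $\Lambda$ be the closure of the set of pairs $(\xi,y)$ with $\xi$ a smooth point of $V'$ and $y\perp T_\xi V'$. It is geometrically irreducible of dimension $d$. Let $\Gamma$ be the closure of its projection to the $y$ variable. The form $y\cdot d\xi$ vanishes on $\Lambda$. It follows that for $(\xi,y)$ in a dense open subset of $\Lambda$, the variety $V'$ contains $\xi+(T_y\Gamma)^\perp$. This is the classical reflexivity theorem \cite{Kl86}. It holds in characteristic zero, and hence for large $q$, with an open set of bounded complexity. By the Lang--Weil estimate this open set has an $F$-point. Thus $V$ contains an affine subspace of dimension $d-\dim\Gamma$, and so $\dim\Gamma\ge d-k>j$.

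Choose an $F$-linear map to $\mathbb A^{j+1}$ that is dominant on $\Gamma$. The image of $Z$ lies in a hypersurface of bounded degree. Pulling back the square of its equation gives a polynomial $g$ over $F$ that vanishes on $Z$, while $g_{\rm top}$ does not vanish on $\Gamma$. Choose $(\xi_0,y_0)\in\Lambda(F)$ with $\xi_0$ smooth and $g_{\rm top}(y_0)\ne0$. There is a polynomial $h$ over $F$, of bounded degree, that vanishes on $V'$ and has $\nabla h(\xi_0)=y_0$.

Now split $u$ according to whether $g_{\rm top}(\nabla h(\xi))$ vanishes. The part where it does not is bounded by Lemma \ref{weighted}(b). The other part has spectrum in a proper subvariety of $V'$ of bounded degree, and is bounded by induction.
\end{proof}

Combining the three lemmas, we obtain an uncertainty principle.

\begin{lemma}\label{uncertainty}
There is $0<\eps<1$, depending only on $d$ and $D$, with the following property for large $q$. Let $\cG$ be a family of polynomials over $F$ of degree at most $\eps q$, whose common zero set in $\Fb^d$ has dimension less than $d-k$. If $X$ is its common zero set in $F^d$, then $W(X)=0$.
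\end{lemma}

\begin{proof}
Let $\eta=\tau/(2D)$, and take $\eps$ from Lemma \ref{structure}. Call a subset of $F^d$ \emph{closed} if it is the common zero set of polynomials of degree at most $\eta q$. Allowing coefficients in $\Fb$ gives the same sets. Suppose that $W(X)\ne0$. Choose a minimal closed set $X'\subset X$ with $W(X')\ne0$, and a unit vector $u\in W(X')$. Put $\nu=|u|^2$.

Let $P$ have degree at most $\eta q$. If $P$ vanishes on $X'$, its zero set has measure $1$. Otherwise $X''=X'\cap\{P=0\}$ is a smaller closed set, so $W(X'')=0$. Lemma \ref{weighted}(a) then gives $\nu(P=0)\le\eta D<\tau$.

Thus Lemma \ref{structure} applies, and gives a variety $Z$ of bounded degree with $\nu(Z)\ge\tau$. Every member of $\cG$ vanishes on $Z$, so $\dim Z<d-k$. By Lemma \ref{bounded}, $\nu(Z)\lesssim q^{-1}$. This is a contradiction for large $q$.
\end{proof}

\section{Proof of Theorem \ref{main}}

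We use polynomials with prescribed multiplicities, as in \cite{Dv09,DKSS}. Put $s=d-k$ and $K=\lfloor\eps q\rfloor$, with $\eps$ as in Lemma \ref{uncertainty}. Let $w\ge0$ be a function on $F^d$ with $\|w\|_s=c_0q$, where $c_0=c_0(d,\eps)$ is small, and put $m(x)=\lfloor w(x)\rfloor$. Let $\cG$ consist of all nonzero polynomials over $F$ of degree at most $K$ that vanish to order at least $m(x)$ at every $x\in F^d$.

We claim that $\cG$ has no common zero set of dimension $s$. Let $Z$ be irreducible of dimension $s$, and let $\pi$ be a linear map to $\mathbb A^s$ over $\Fb$ that is dominant on $Z$. Since
$$\sum_x\binom{m(x)+s-1}{s}\le\sum_xm(x)^s\le(c_0q)^s<\binom{K+s}{s},$$
some nonzero $g_0$ of degree at most $K$ vanishes to order at least $m(x)$ at each $\pi(x)$. Then $g_0\circ\pi$ is an $\Fb$-linear combination of members of $\cG$, and it does not vanish on $Z$. This proves the claim.

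By Lemma \ref{uncertainty}, the common zero set $X\subset F^d$ of $\cG$ has $W(X)=0$. It contains every $x$ with $m(x)\ge1$. If $u$ has spectrum in $V$, Lemma \ref{weighted}(a) gives
$$\sum_xw(x)|u(x)|^2\le\|u\|_2^2+\sum_xm(x)|u(x)|^2\le(1+\eps D)\|u\|_2^2\lesssim q^{-1}\|w\|_s\|u\|_2^2.$$
By duality, $\|u\|_r^2\lesssim q^{-1}\|u\|_2^2$ for $r=\frac{2s}{s-1}$. For $u=(fd\sigma)^\vee$, \eqref{parseval} gives $\|u\|_2^2=q^d|V|^{-1}\|f\|^2_{L^2(V,d\sigma)}\lesssim q\|f\|^2_{L^2(V,d\sigma)}$. Hence $R^*(2\to\frac{2s}{s-1})\lesssim1$.

Interpolation with $R^*(1\to\infty)\le1$ gives the boundary line in the second condition of \eqref{nec} for $p\le2$. Larger $r$ follow from the nesting of the $L^r(F^d)$ norms. This completes the proof.

\section{Counting points over prime fields}\label{sec:structure}

In this section we prove Lemma \ref{structure}. Let $h_\Omega(t)$ be the dimension of the space of restrictions to $\Omega$ of polynomials of degree at most $t$. If $\Omega$ has pure dimension $j$, then by \cite{Ch89}
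\begin{equation}\label{hilbup}
h_\Omega(t)\le\deg\Omega\binom{t+j}{j}.
\end{equation}

\subsection{Hilbert functions}
The first part of the next lemma is due to Chardin and Philippon \cite{CP99}. We recall the argument because it also gives the second part.

\begin{lemma}\label{hilb}
Let $\Omega$ be a union of $j$-dimensional components of the zero set of a family of polynomials of degree at most $\delta$, where $\delta\ge1$. Put $\Delta=\deg\Omega$. There is an integer $C=C(d)$ such that
\begin{enumerate}
\item $h_\Omega(t)\ge\Delta\binom{t-C\delta+j}{j}$ for $t\ge C\delta$;
\item if $\Omega$ is irreducible, its ideal contains $d-j$ polynomials of degree at most $C\delta$ whose differentials are independent at the generic point of $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=d-j$. Take general linear coordinates $(y,z)\in\mathbb A^j\times\mathbb A^n$. The geometric generic fibre of $\Omega$ over the $y$-space consists of $\Delta$ distinct points. They are isolated zeros of $n$ polynomials in $z$ of degree at most $\delta$. By the duality given by the Bezoutian \cite{SS75}, polynomials of degree at most $n(\delta-1)$ take arbitrary values at such isolated zeros. So there are $\Delta$ monomials in $z$, of degree at most $n\delta$, whose restrictions to $\Omega$ are independent over $\Fb(y)$. Multiplying them by monomials in $y$ proves (1).

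Squaring the interpolating polynomials shows that degree $t_1=2n\delta+1$ suffices to prescribe both the values and the first $z$-derivatives at these points. Hence, among polynomials of degree at most $t$, those vanishing on $\Omega$ together with their gradients have codimension at least $(n+1)\Delta\binom{t-t_1+j}{j}$. Suppose that the gradients of the polynomials of degree at most $t$ in the ideal of $\Omega$ have generic rank less than $n$. Then the vanishing on $\Omega$ of such a gradient is detected by $n-1$ fixed partial derivatives. So the same codimension is at most $n\,h_\Omega(t)$. This contradicts \eqref{hilbup} when $t=C\delta$ and $C$ is large.
\end{proof}

\subsection{Stepanov's method}
The next lemma adapts the method of Stepanov and of St\"ohr and Voloch \cite{SV86} to higher dimensions. The degree of $Z$ is allowed to be much larger than $q$.

\begin{lemma}\label{stepanov}
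For every integer $M\ge1$ there are $\Delta_0$ and $C_M$ such that the following holds for large primes $q$. Let $Z$ be as in Lemma \ref{hilb}, geometrically irreducible and defined over $F$, of dimension $j\ge1$ and degree $\Delta>\Delta_0$. Then
$$|Z(F)|\le\Delta q^{j-1}\Big(\frac qM+C_M\delta\Big).$$
\end{lemma}

\begin{proof}
If a polynomial $P$ does not vanish on $Z$, then $P$ has at most $\Delta q^{j-1}\deg P$ zeros in $Z(F)$. Moreover,
\begin{equation}\label{SZ}
\sum_{x\in Z(F)\ {\rm smooth}}\ord_x(P|_Z)\le\Delta q^{j-1}\deg P .
\end{equation}
Indeed, the divisor of $P$ is a cycle of dimension $j-1$ and degree at most $\Delta\deg P$. Slicing each component by the hyperplanes $x_i=c$, $c\in F$, bounds the sum of its multiplicities at $F$-points.

By Lemma \ref{hilb}(2) there is a Jacobian minor $J$ over $F$, of degree $O(\delta)$, that does not vanish on $Z$. After reordering, $x_1,\dots,x_j$ are local coordinates on $Z$ wherever $J\ne0$. Let $\partial_1,\dots,\partial_j$ be the corresponding derivations of the function field $F(Z)$. Each application of $\partial_i$ adds a bounded power of $J$ to the denominator and $O(\delta)$ to the degree of the numerator. We may discard the points with $J=0$.

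Choose $a$ so large that $\mu=Ma$ satisfies $\binom{\mu-1+j}{j}<\binom{a+j+1}{j+1}$, and put $\Delta_0=a^d$. By B\'ezout's theorem, $Z$ is not a component of the zero set of the polynomials of degree at most $a$ in its ideal. So $h_Z(a)\ge\binom{a+j+1}{j+1}$. Let $w_1,\dots,w_r$ be monomials forming a basis of the polynomials of degree at most $a$ on $Z$. There are fewer than $r$ multi-indices $\alpha$ with $|\alpha|<\mu$. By Cramer's rule there are polynomials $u_i$ over $F$, of degree $O_M(\delta)$ and not all zero on $Z$, such that
$$\sum_iu_i\,\partial^\alpha w_i=0\quad\mbox{on $Z$}\qquad(|\alpha|<\mu).$$
Put $P=\sum_iu_iw_i^q$. Let $x_0\in Z(F)$ have $J(x_0)\ne0$. Modulo the $\mu$-th power of the maximal ideal at $x_0$,
$$w_i^q\equiv w_i(x_0)\equiv\sum_{|\alpha|<\mu}\frac{(x_0-x)^\alpha}{\alpha!}\,\partial^\alpha w_i.$$
Thus $P$ vanishes to order $\mu$ at $x_0$. Since $\deg P\le aq+O_M(\delta)$, the lemma follows from \eqref{SZ} unless $P$ vanishes on $Z$.

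Suppose that it does. Choose an $F$-basis of the span of the $u_i$ in $F(Z)$. Since the $w_i$ are independent over $F$, the relation $P=0$ shows that this basis is dependent over $F(Z)^q$. A minimal dependent subset gives a relation $u'_0=\sum_{l\ge1}v_l^qu'_l$. Here $u_1',u_2',\dots$ are independent over $F(Z)^q$, and some $v=v_l$ is nonconstant. Because $q$ is prime, $F(Z)^q$ is the field of constants of the $\partial_i$. So $u_1',u_2',\dots$ have a nonzero generalized Wronskian involving derivatives of order at most $r$. Cramer's rule gives $v^q=A/B$, with polynomials $A,B$ over $F$ of degree $O_M(\delta)$.

At a point $x_0\in Z(F)$ with $JB\ne0$, the function $v$ is regular and takes a value $c\in F$. The polynomial $A-cB=B(v-c)^q$ is not zero on $Z$, and it vanishes to order at least $q$ at $x_0$. By \eqref{SZ}, each of the $q$ values of $c$ accounts for $O_M(\Delta\delta q^{j-2})$ points. The points with $B=0$ number $O_M(\Delta\delta q^{j-1})$. This completes the proof.
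\end{proof}

\subsection{Proof of Lemma \ref{structure}}
Choose $\eps=\eps_0\ll\eps_1\ll\dots\ll\eps_{2d}=\eta$, each sufficiently small in terms of the next, and put $t_i=\lfloor\eps_iq\rfloor$. Let $Y_i$ be the common zero set in $\Fb^d$ of all polynomials of degree at most $t_i$ that vanish on the support of $\nu$. The local dimension of $Y_i$ at a given point drops at most $d$ times as $i$ increases. So for some $i$ the local dimensions of $Y_i$ and $Y_{i+1}$ agree on a set of measure at least $1/2$. Hence, for some $j$, the union $\Omega$ of the common $j$-dimensional components of $Y_i$ and $Y_{i+1}$ has $\nu(\Omega)\ge2\tau$.

Let $\Omega'$ be a union of components of $\Omega$ with $\deg\Omega'\le\frac23\deg\Omega$. By \eqref{hilbup} and Lemma \ref{hilb}(1), with $\delta=t_i$, some polynomial of degree at most $t_{i+1}$ vanishes on $\Omega'$ but not on $\Omega$. Since $\Omega\subset Y_{i+1}$, it does not vanish on the support of $\nu$. Thus $\nu(\Omega')<\tau$.

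It follows that $\Omega$ is not the union of two such sets $\Omega'$. So it has a component $Z$ with $\deg Z\ge\frac13\deg\Omega$. The other components together have measure less than $\tau$, and therefore $\nu(Z)\ge\tau$. Every conjugate of $Z$ is a component of $\Omega$ with the same $F$-points, so $Z$ is defined over $F$. Also $Z\subset Y_0$.

It remains to bound $\Delta=\deg Z$, and we may assume $j\ge1$. By Lemma \ref{hilb}, $h_Z(t_{i+1})\gtrsim\Delta(\eps_{i+1}q)^j$. Apply Lemma \ref{stepanov} with $M$ large in terms of $\eps_{i+1}$, and with $\eps_i$ small in terms of $M$. If $\Delta>\Delta_0$, it gives $|Z(F)|<h_Z(t_{i+1})$. Then some polynomial of degree at most $t_{i+1}$ vanishes on $Z(F)$ but not on $Z$. Its zero set has measure at least $\tau$, and hence measure $1$. So it vanishes on $Y_{i+1}\supset Z$, a contradiction.

\section{The weighted estimate}\label{sec:weighted}

In this section we prove Lemma \ref{weighted}. We write $H^*(\cdot)$ for $\ell$-adic cohomology over $\Fb$, and we suppress Tate twists. Call a class in $H^{2i}$ of a projective variety \emph{algebraic} if it is a rational combination of classes $\ch_i$ of vector bundles. Products of divisor classes are algebraic, and so are the classes of regularly embedded subvarieties. We need the following inequality, which is proved in Section \ref{sec:HR}.

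\begin{lemma}\label{HR}
Let $X$ be an irreducible projective variety of dimension $2m\ge4$ over $\Fb$, possibly singular, and let $H$ be an ample $\Q$-divisor. If $\alpha\in H^{2m}(X)$ is algebraic and $H\alpha=0$, then $(-1)^m\int_X\alpha^2\ge0$.
\end{lemma}

We will write the weighted estimate as a Cauchy--Schwarz inequality between two families of cycles. The model for this is Weil's use of the Hodge index theorem.

\subsection{Reduction to an incidence estimate}
We may assume that $\cG=\{g_1,g_2,\dots\}$ is finite. Choose $\lambda_i\in\Fb$ such that $1,\lambda_1,\lambda_2,\dots$ are independent over $F$, and put $g=\sum\lambda_ig_i$. Put $n=d+2$. Let $P=\bP^{n+1}$ have affine coordinates $(x,z,z',c)$, where $x\in\mathbb A^d$. In the dual space $P^*$ we use the affine chart of hyperplanes
$$x\cdot\xi+z\zeta+z'\zeta'=c+s,$$
with coordinates $(\xi,\zeta,\zeta',s)$. Let $S\subset P$ and $T\subset P^*$ be the closures of
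$$\{z=g(x)\}\qquad\mbox{and}\qquad\{\zeta'=\lambda_1h(\xi)\}.$$
These are irreducible hypersurfaces, smooth in the affine charts. We may assume that their degrees are $K$ and $D$. Their affine $F$-points form the sets
$$A=X\times\{0\}\times F\times F\qquad\mbox{and}\qquad B=V\times F\times\{0\}\times F.$$
For $y=(x,0,z',c)\in A$ we put $m(y)=m(x)$. The tangent hyperplane to $T$ at $\eta\in B$ is a point $y_\eta\in P$. Since $T$ is a cylinder in $s$, this point lies at infinity. Likewise, the tangent hyperplane to $S$ at a point of $A$ lies outside the chart of $P^*$.

For a function $\phi$ on $P^*(F)$ put $R\phi(y)=\sum_{\eta\ni y}\phi(\eta)$, and let $R^t$ be the transpose of $R$. On functions of mean zero, $R^tR=q^n$. Let $\mathcal A$ be the space of rational-valued functions supported on $A$ whose sums in the variable $c$ vanish. Let $\mathcal B$ be the corresponding space for $B$ and the variable $s$. If $G\in\mathcal A$, then $R^tG$ vanishes outside the chart of $P^*$, and $1_BR^tG\in\mathcal B$.

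We define a subspace $\mathcal B_0\subset\mathcal B$. In case (a), it consists of those $\phi$ that agree on $T(F)$ with a function $\tilde\phi$ of mean zero such that $R\tilde\phi=0$ on $S(F)$. In case (b), it consists of those $\phi$ supported on points $\eta$ with $y_\eta\notin S$. We will prove that
\begin{equation}\label{radon}
\sum_{y\in A}m(y)|R\phi(y)|^2\le KDq^{n-1}\sum_\eta|\phi(\eta)|^2\qquad(\phi\in\mathcal B_0).
\end{equation}
This inequality then extends to $\mathcal B_0\otimes\mathbb C$.

To deduce Lemma \ref{weighted}, write $u=\sum_{\xi\in V} f(\xi)e(x\cdot\xi)$ and put $\phi(\xi,\zeta,0,s)=f(\xi)e(s)$. In case (a), the condition $W(X)=0$ says by duality that $f$ extends to a function $\tilde f$ on $F^d$ with $\sum_\xi\tilde f(\xi)e(x\cdot\xi)=0$ for $x\in X$. The function $\tilde\phi$ formed from $\tilde f$ in the same way has $R\tilde\phi=0$ on $A$ and at infinity. In case (b), $y_\eta\in S$ is equivalent to $g_{\rm top}(\nabla h(\xi))=0$. So $\phi\in\mathcal B_0\otimes\mathbb C$ in both cases. Finally, $R\phi(x,0,z',c)=q\,u(x)e(-c)$, and $\sum|\phi|^2=q^{2-d}\|u\|_2^2$ by \eqref{parseval}. Inserting these into \eqref{radon} gives the lemma.

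\subsection{Two families of cycles}
Let $\eta^{(q)}$ be obtained by raising the homogeneous coordinates of $\eta$ to the power $q$. The variety
$$\cP=\{(y,\eta)\in P\times P^*:\ y\cdot\eta=y\cdot\eta^{(q)}=0\}$$
is smooth of dimension $2n$. Let $H$ and $H^*$ be the hyperplane classes of $P$ and $P^*$. The projection to $P^*$ is a $\bP^{n-1}$-bundle away from the $F$-points. Its fibre over $\eta\in P^*(F)$ is $Z_\eta=\eta^\perp\times\{\eta\}\cong\bP^n$. For $y\in P(F)$ we also have $Z_y=\{y\}\times y^\perp\subset\cP$.

The normal bundle $N$ of $Z_\eta$ is the kernel of $T_\eta P^*\otimes\mathcal O\to\mathcal O(1)$, so $c(N)=(1+H)^{-1}$. Therefore
$$Z_\eta^2=(-1)^n,\qquad Z_y\cdot Z_\eta=\begin{cases}1&\mbox{if }y\in\eta,\\0&\mbox{otherwise.}\end{cases}$$
Put $Z(\phi)=\sum\phi(\eta)Z_\eta$ and $Z'(G)=\sum G(y)Z_y$. The bundle structure shows that $H^{2n}(\cP)$ is spanned by the $Z_\eta$ and by monomials in $H,H^*$. Pairing with these classes, we find that for functions of mean zero
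\begin{equation}\label{inversion}
Z'(G)=(-1)^nZ(R^tG),\qquad Z(\phi)=(-q)^{-n}Z'(R\phi).
\end{equation}

Let $\cP_T\subset\cP$ be the preimage of $T$, and let $\eta\in B$. The equation of $T$ induces a section of $N^\vee$ with a single simple zero, at $(y_\eta,\eta)$. So $\cP_T$ is smooth along $Z_\eta$ except at this point, which we call the \emph{node}. Near the node there are coordinates $a_1,\dots,a_n,b_1,\dots,b_n$ on $\cP$ such that
$$Z_\eta=\{b=0\},\qquad\cP_T=\Big\{\sum a_ib_i=0\Big\}.$$
Fix $1\le w<q$, and blow up the node with weight $w$ on the $a_i$ and weight $1$ on the $b_i$. We regard the result $Y$ as a Deligne--Mumford stack. It is smooth along the fibre over $\eta$. This fibre is the union of the exceptional divisor $E$ and the strict transform $\tilde Z$ of $Z_\eta$. Define
$$\beta_\eta=[\tilde Z]-\frac{(-E)^{n-1}}{1+w}\in H^{2n-2}(Y).$$

\begin{lemma}\label{node}
Let $\Phi$ be the pullback to $Y$ of the class of a smooth point of $T$. Then
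$$H\beta_\eta=\Phi-Z_\eta,\qquad(1+w)E\beta_\eta=-Z_\eta,$$
where $Z_\eta$ is pulled back from $\cP$. Moreover,
$$\int_YH\beta_\eta^2=(1+w)\int_YE\beta_\eta^2=(-1)^{n-1}.$$
\end{lemma}

\begin{proof}
A general hyperplane of $P$ misses the node. Away from the node, the normal bundle of $Z_\eta$ in $\cP_T$ has Chern class $(1+H)^{-1}$. This gives $\int H\beta_\eta^2=(-1)^{n-1}$.

The divisor $E$ is the quadric $\sum a_ib_i=0$ in a weighted projective space. Put $\kappa=-E|_E$ and $\Lambda=\tilde Z\cap E=\{b=0\}$. Then $\int_E\kappa^{2n-2}=(1+w)w^{-n}$ and $\int_\Lambda\kappa^{n-1}=w^{-n}$. The normal bundle of $\Lambda$ in $E$ has Chern class $(1+\kappa)^n/(1+(1+w)\kappa)$, so
$$\Lambda^2=\frac{1-(-w)^n}{(1+w)w^n}.$$
Hence $\beta_\eta|_E=\Lambda-\kappa^{n-1}/(1+w)$ is orthogonal to $\kappa^{n-1}$ and has square $(-1)^{n-1}/(1+w)$.

The complement of $\{a=0\}\cong\bP^{n-1}$ in $E$ is a vector bundle over $\Lambda$. So $H_{2n-2}(E)$ has dimension two, and $H_{2n-2}(\tilde Z\cup E)$ is spanned by it and by a hyperplane of $Z_\eta$. Consequently a class of degree $2n$ supported on $\tilde Z\cup E$ is determined by its intersection numbers with $H^{n-1}$, $E^{n-1}$ and $\beta_\eta$. For the classes $H\beta_\eta$, $\Phi$, $Z_\eta$ and $(1+w)E\beta_\eta$ these numbers are
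$$(1,0,(-1)^{n-1}),\qquad(1,0,0),\qquad(0,0,(-1)^n),\qquad(0,0,(-1)^{n-1}).$$
The identities follow.
\end{proof}

Let $Y_T$ be obtained by blowing up the nodes of all $\eta\in B$ with $w=1$.

The same construction applies with the roles of $P$ and $P^*$ exchanged, on the variety $\cP'=\{y\cdot\eta=y^{(q)}\cdot\eta=0\}$. The map $(y,\eta)\mapsto(y,\eta^{(q)})$ is a finite flat map $\cP\to\cP'$ of degree $q^n$. It pulls back the hyperplane class of $P^*$ to $qH^*$, and the fibre over $y\in P(F)$ to $Z_y$. We blow up the node of each $y\in A$ in $\cP'_S$ with $w_y=\max(m(y)-1,1)$, and pull the result back to $\cP$. This gives a space $Y_S$ with divisors $E_y$ and classes $\alpha_y$.

When $m(y)\ge2$ we choose the coordinates at the node as follows. The tangent hyperplane to $S$ at $y$ is $\{z=0\}$. Normalize nearby hyperplanes so that the coefficient of $z$ is $1$, and let $\eta_1,\dots,\eta_n$ be the coefficients of the other affine variables $(y_1,\dots,y_n)=(x,z',c)$. Put $b_i=y_i^q-y_i$. On $\cP'$ we have $z^q-z=-\sum\eta_ib_i$. We can write $g^q-g=\sum b_i\gamma_i$ locally, with $\gamma_i\in(b_1,\dots,b_n)^{m(y)-1}$. Then $\cP_S'$ is given by $\sum a_ib_i=0$, with $a_i=\eta_i+\gamma_i$.

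In these coordinates each $\eta_i$ has weight at least $m(y)-1$. The $q$-th power of the equation of $T$ is a form of degree $D$ in $\eta_1,\dots,\eta_n$. Therefore
\begin{equation}\label{effective}
\mbox{the preimage of $T$ in $Y_S$ contains }\ \frac{D(m(y)-1)}{q}E_y .
\end{equation}

\subsection{Proof of \eqref{radon}}
Let $\mathcal X=Y_S\times_{\cP}Y_T$. The nodes of the two families are distinct. So $\mathcal X$ is locally a Cartier divisor in $Y_S$ or in $Y_T$, and it has pure dimension $2n-2$. By \eqref{effective}, the cycle
$$\Xi=[\mathcal X]-\sum_{y\in A}\frac{D(m(y)-1)}{q}[E_y]$$
is effective. Classes belonging to different points of one family have disjoint supports. By Lemma \ref{node} and the projection formula,
\begin{equation}\label{gram}
\int_\Xi\beta_\eta^2=(-1)^{n-1}K,\qquad
\int_\Xi\alpha_y^2=(-1)^{n-1}Dq^{n-1}\Big(1-\frac{m(y)-1}{1+w_y}\Big)=(-1)^{n-1}\frac{Dq^{n-1}}{m(y)}.
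\end{equation}
The supports of $\alpha_y$ and $\beta_\eta$ meet only if $y\in\eta$, and then only at $(y,\eta)$, which is not a node. At that point $Z_y$ and $Z_\eta$ are transversal in $\cP$, and $\cP_S\supset Z_y$ and $\cP_T\supset Z_\eta$ are smooth. So $\int_\Xi\alpha_y\beta_\eta$ is $1$ if $y\in\eta$, and $0$ otherwise.

Put $\beta(\phi)=\sum\phi(\eta)\beta_\eta$ and $\alpha(G)=\sum G(y)\alpha_y$. For a small rational $\epsilon>0$ and every rational $b\ge1$, the class
$$L=H^*+bH-2\epsilon\sum_{\eta\in B} E_\eta-\epsilon\sum_{y\in A}(1+w_y)E_y$$
is ample on the coarse space of $\mathcal X$. The class $\beta_\eta$ is supported over a point of $P^*$ and away from the $E_y$, so it is killed by $H^*$ and by the $E_y$. Similarly, $\alpha_y$ is killed by $H$ and by the $E_\eta$. By Lemma \ref{node}, for $\phi\in\mathcal B$ and $G\in\mathcal A$ we have
\begin{equation}\label{Laction}
L\beta(\phi)=-(b-\epsilon)Z(\phi),\qquad L\alpha(G)=-(q^{-1}-\epsilon)Z'(G)\qquad\mbox{on }\mathcal X .
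\end{equation}

The class $Z_\eta$ vanishes on $\mathcal X$ if $\eta\notin T$, and $Z_y$ vanishes on $\mathcal X$ if $y\notin S$. We claim that $Z(\phi)=0$ on $\mathcal X$ for $\phi\in\mathcal B_0$. In case (a), \eqref{inversion} gives $Z(\phi)=Z(\tilde\phi)=(-q)^{-n}Z'(R\tilde\phi)=0$ on $\mathcal X$. In case (b), $Z_\eta=-2E_\eta\beta_\eta$, and $E_\eta$ does not meet the preimage of $S$. This proves the claim.

Given $\phi\in\mathcal B_0$ and $G\in\mathcal A$, put
$$\phi_b=(-1)^{n+1}\frac{q^{-1}-\epsilon}{b-\epsilon}\,1_BR^tG,\qquad\omega=\beta(\phi+\phi_b)+\alpha(G).$$
By \eqref{inversion} and \eqref{Laction}, $L\omega=0$. Each component of $\Xi$ has a finite cover by a projective variety \cite[Th\'eor\`eme 16.6]{LMB}, and on this cover $\omega$ is algebraic. Thus Lemma \ref{HR} gives $(-1)^{n-1}\int_\Xi\omega^2\ge0$. Letting $b\to\infty$ and using \eqref{gram}, we obtain
$$K\sum_\eta\phi(\eta)^2+2(-1)^{n-1}\sum_{y\in A}G(y)R\phi(y)+Dq^{n-1}\sum_{y\in A}\frac{G(y)^2}{m(y)}\ge0 .$$
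The choice $G=(-1)^n(Dq^{n-1})^{-1}\,m\,1_AR\phi\in\mathcal A$ gives \eqref{radon}.

\section{The Hodge--Riemann inequality}\label{sec:HR}

It remains to prove Lemma \ref{HR}. For smooth $X$ it is the non-strict inequality in Grothendieck's standard conjecture of Hodge type. That conjecture is classical for surfaces. It was proved for abelian fourfolds by Ancona \cite{An21}, and a proof for all abelian varieties is announced in \cite{OAI}. See also \cite{Ha26} for Hermitian varieties. We know of no reference for the statement that we need, so we give a proof. It combines the hard Lefschetz theorem with a tensor power argument, in the spirit of Deligne's work on the Weil conjectures. The notation of this section is independent of the previous ones.

Varieties are irreducible and defined over $\Fb$, which has odd characteristic. We use the following standard facts.

\begin{enumerate}
\item[(A)] Intersection cohomology $IH^*$ of a projective variety satisfies Poincar\'e duality, the hard Lefschetz theorem and the decomposition theorem \cite{BBD}. For a morphism to a curve, the groups $IH^*$ of the general fibres form semisimple local systems, whose invariants come from the total space. A projective variety $X$ has a smooth alteration $X'$ \cite{dJ96}. The decomposition theorem gives a surjective $H^*(X)$-linear map $\tr:H^*(X')\to IH^*(X)$ that extends the trace and is compatible with integration.
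\item[(B)] An algebraic class that vanishes in $IH^{2i}(X)$ vanishes in $H^{2i}(X)$. Indeed, the cone of $\Q_\ell\to IC_X[-\dim X]$ has weights at most $0$. So the kernel of $H^{2i}\to IH^{2i}$ has weights less than $2i$, whereas an algebraic class has weight $2i$.
\item[(C)] If $X$ is a projective scheme of dimension $e$, and $\gamma\in H^e(X)$ is killed by the hyperplane class, then $\gamma$ vanishes on a general hyperplane section. This follows from Artin vanishing and generic base change \cite{SGA}. If $U$ is a locally closed subvariety of a projective space, then restriction to a general hyperplane section is bijective on $IH^i(U)$ for $i<\dim U-1$ \cite[Corollary 3.4.1]{Ka93}.
\end{enumerate}

\subsection{Adding an effective divisor to an ample one}

\begin{lemma}\label{core}
Let $Y\to\bar Y$ be a morphism of projective varieties of dimension $2m+1$ that is an isomorphism outside a finite subset of $\bar Y$. Let $L$ be an ample $\Q$-divisor on $\bar Y$. Let $S$ be a positive rational multiple of an effective Cartier divisor on $\bar Y$ that avoids this finite set. Suppose that $\gamma\in H^{2m}(Y)$ satisfies
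$$(L+S)\gamma=0\qquad\mbox{and}\qquad(L\gamma)|_S=0.$$
Then $\int_YL\gamma^2=\int_YS\gamma^2=0$.
\end{lemma}

\begin{proof}
After scaling, $S$ is a Cartier divisor with equation $s$. Choose $c$ such that $L_1=cL$ and $L_2=cL-S$ are very ample on $\bar Y$. Then
$$L_2\gamma=\mu L_1\gamma,\qquad\mu=1+1/c>1.$$
Take general divisors $G=\{g=0\}\in|L_2|$ and $G_\infty=\{g_\infty=0\}\in|L_1|$. By (C), $\gamma$ vanishes on $G\cap S$. The class $L_1\gamma=-cS\gamma$ is a multiple of the Gysin image of $\gamma|_S$. It therefore vanishes on $G$, as well as on $S$. By (C) again, $\gamma$ vanishes on $G\cap G_\infty$ and on $S\cap G_\infty$. By the Mayer--Vietoris sequence there is $\theta\in H^{2m}(G\cup S)$ with
$$\theta|_G=\gamma|_G,\qquad\theta|_S=0.$$

\smallskip\noindent\emph{A pencil.} Let $\cD\subset Y\times\bP^1$ be the total space of the pencil $\cD_t=\{gs=tg_\infty\}$, so that $\cD_0=G\cup S$. Let $\cD'$ be a smooth alteration of $\cD$, and let $\fib$ be the class of a fibre. The class $L_1-\fib$ is represented by a divisor whose components map into $G\cap G_\infty$ or $S\cap G_\infty$. Hence
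\begin{equation}\label{base}
L_1\gamma=\fib\gamma\qquad\mbox{in }H^*(\cD').
\end{equation}
Next we compare the divisors of $t$ and $g$ on $\cD'$. On a component of either divisor that maps into $S$ or $G_\infty$, the relevant class ($\theta$ or $\gamma$, respectively) vanishes. On any other component, $\ord t=\ord g$ and $\theta=\gamma$. So for every $\eta\in H^{2m}(\cD')$,
\begin{equation}\label{special}
\int_{[\cD'_0]}\theta\eta=\int_{\cD'}L_2\gamma\eta=\mu\int_{\cD'}\fib\gamma\eta .
\end{equation}

Let $\mathcal R$ be the local system $t\mapsto IH^{2m}(\cD_t)$ on a dense open set $U\subset\bP^1\setminus\{0\}$. Let $\theta'\in\mathcal R$ be the image of $\theta$ under specialization from $t=0$ to the geometric generic fibre. The left side of \eqref{special} is the pairing of $\theta'$ with $\tr\eta$ on that fibre. By (A), every invariant of $\mathcal R$ has the form $\tr\eta$. It follows that
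\begin{equation}\label{invariant}
\mbox{the invariant component of $\theta'$ is }\mu\gamma .
\end{equation}

\smallskip\noindent\emph{Independent copies.} Let $M$ be large, and put $\Sigma=\bP^1\setminus U$. Choose maps $\varphi_1,\dots,\varphi_M:\bP^1\to\bP^1$ of degree two that fix $0$ and are unramified over $\Sigma$, such that the sets $\varphi_i^{-1}(\Sigma)\setminus\{0\}$ are disjoint. We claim that the invariants of $\bigotimes_i\varphi_i^*\mathcal R$ are the tensor product of the invariants of the copies of $\mathcal R$.

To see this, let $\mathcal R_1$ be a nontrivial irreducible summand of $\mathcal R$. Its pullback by $\varphi_i$ is irreducible, because $\varphi_i$ is totally ramified at a point over $U$. Since $\bP^1$ is simply connected, $\mathcal R_1$ is ramified at some point of $\Sigma$. So $\varphi_i^*\mathcal R_1$ is ramified at a point where all the other factors are unramified. Its dual therefore cannot embed in a tensor product of summands of the other factors. This proves the claim.

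\smallskip\noindent\emph{The tensor power.} Let
$$\cT=\{(y_1,\dots,y_M,z)\in\bar Y^M\times\bP^1:\ y_i\in\cD_{\varphi_i(z)}\mbox{ for all }i\}.$$
This is an irreducible variety of dimension $2mM+1$. Let $\tilde\cT$ be its blow-up along the ideal $(z,g(y_1),\dots,g(y_M))$, with exceptional Cartier divisor $E$. Let $\cT'$ be a smooth alteration of $\tilde\cT$ that maps to each copy of $\cD'$. Put $v=\gamma^{\otimes M}\in H^{2mM}(\cT')$, and now let $\fib$ denote the class of a fibre of $z$. Let $L_2^{(i)}$ be the pullback of $L_2$ from the $i$-th factor. By \eqref{base},
\begin{equation}\label{cheap}
L_2^{(i)}v=2\mu\,\fib v .
\end{equation}

Let $\Gamma$ be a prime divisor of $\cT'$ lying over $z=0$. There are three possibilities.
\begin{itemize}
\item Some $y_i$ maps $\Gamma$ into $G\cap S$. Then $v$ and $\theta^{\otimes M}$ both vanish on $\Gamma$.
\item Some $y_i$ maps $\Gamma$ into $S$ but not into $G$. Then $\ord_\Gamma E=0$, and $\theta^{\otimes M}$ vanishes on $\Gamma$.
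\item No $y_i$ maps $\Gamma$ into $S$. Then $z$ divides each $g(y_i)$ along $\Gamma$, so $\ord_\Gamma E=\ord_\Gamma z$. Also $\theta^{\otimes M}=v$ on $\Gamma$.
\end{itemize}
Hence, for every $\eta\in H^{2mM}(\cT')$,
$$\int_{\cT'}Ev\eta=\int_{[\cT'_0]}\theta^{\otimes M}\eta .$$
The right side is the pairing of $\theta'^{\otimes M}$ with the invariant class $\tr\eta$ on the geometric generic fibre of $\cT$. By the claim and \eqref{invariant}, it equals $\mu^M\int\fib v\eta$. Thus
\begin{equation}\label{expensive}
Ev=\mu^M\fib v.
\end{equation}

The class $\fib+\sum_iL_2^{(i)}-E$ is globally generated and relatively ample on $\tilde\cT$. So
$$\mathcal L=b\fib+2\sum_iL_2^{(i)}-E$$
is ample for every rational $b>1$. Take $b=\mu^M-4M\mu$, which exceeds $1$ when $M$ is large. Then \eqref{cheap} and \eqref{expensive} give $\mathcal Lv=0$. By the hard Lefschetz theorem, $\tr v=0$ in $IH^{2mM}(\tilde\cT)$. On a general fibre, $\tr v$ is a nonzero multiple of $\gamma^{\otimes M}$. Hence $(\int_YL_1\gamma^2)^M=0$, and the lemma follows.
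\end{proof}

\subsection{Proof of Lemma \ref{HR}}
We may assume that $H$ is very ample. Suppose that $(-1)^m\int\alpha^2<0$. We will construct a counterexample to Lemma \ref{core}.

\smallskip\noindent\emph{Moving the cycle.} We follow Kleiman \cite{Kl69}. By the Adams operations, $\alpha$ is the full Chern character of a rational $K$-theory class. So there is a vector bundle $\mathcal E$, of rank $r\ge m$, whose Chern character is $re^{tH}$ plus a nonzero multiple of $\alpha$, for some integer $t$. Twist $\mathcal E$ by a large multiple of $H$, and let $Z$ be the locus where $r-m+1$ general sections are dependent. The next degeneracy locus has codimension $2m+2$ and is empty. Thus $Z$ is regularly embedded of codimension $m$, and it is smooth where $X$ is. After rescaling $\alpha$,
$$[Z]=c_m(\mathcal E)=\alpha+\kappa H^m,\qquad\kappa\in\Q .$$
The universal family of these loci is irreducible. So the components $Z_i$ of $Z$ have equal values of each of the intersection numbers used below.

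Let $D=\{\varphi=0\}$ be a general member of $|cH|$ containing $Z$, where $c$ is large. The section $d\varphi$ of $N_Z^\vee(cH)$ has finitely many zeros. They are simple and lie at smooth points of $X$. At each of them there are coordinates with $Z=\{b=0\}$ and $\varphi=\sum_{i=1}^ma_ib_i$. We call these points nodes. Away from the nodes, $Z$ is regularly embedded in $D$. Using a general hyperplane section of $Z$, we define the algebraic class
$$\delta=[Z\cap H]-\frac\kappa cH^m\in H^{2m}(D).$$

\smallskip\noindent\emph{A relation on $D$.} We claim that
\begin{equation}\label{relation}
\delta=\rho\,\alpha|_D,\qquad\mbox{where $\rho\in\Q$ and $\rho\to+\infty$ as $c\to\infty$.}
\end{equation}
Away from the nodes, the pair $Z\subset D$ is a general member of a family whose total spaces are smooth over $X$. By generic base change, $IC_X$ restricts there to $IC_D$ and to $IC_Z$, up to shifts, and the Gysin isomorphisms hold for $Z$ in $X$ and in $D$. Removing the nodes does not change $IH^{2m-2}(D)$. Also $IH^{2m-2}(X)=IH^{2m-2}(X\setminus Z)$, and by (C) this group equals $IH^{2m-2}(D\setminus Z)$. The sequence of cohomology with supports in $Z$ now shows that $IH^{2m-2}(D)$ is spanned by $IH^{2m-2}(X)$ and the classes $[Z_i]$.

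The Gysin images of $\delta$ and $\alpha|_D$ in $X$ are $H\alpha$ and $cH\alpha$, and both are zero. So both classes are orthogonal to $IH^{2m-2}(X)$. On $Z$ we have $\int_Z\alpha=\int_X\alpha^2$. Since $c(N_{Z/D})=c(N_Z)/(1+cH)$ away from the nodes, we also have
$$\int_Z\delta=\int_{Z\cap H}c_{m-1}(N_{Z/D})-\frac\kappa c\deg Z=(-c)^{m-1}\deg Z+O(c^{m-2}).$$
Let $\rho=\int_Z\delta\big/\int_Z\alpha$. By our assumption on the sign of $\int\alpha^2$, it tends to $+\infty$. The class $\delta-\rho\alpha|_D$ is orthogonal to each $[Z_i]$, and hence to all of $IH^{2m-2}(D)$. Now \eqref{relation} follows from (B).

\smallskip\noindent\emph{The contradiction.} Let $\bar Y$ be the blow-up of $X\times\bP^1$ along $D\times\{0\}$. Its exceptional divisor $E$ is a $\bP^1$-bundle over $D$. Let $\fib$ be the class of a fibre over $\bP^1$. The strict transform $X_0\cong X$ of $X\times\{0\}$ is a Cartier divisor of class $\fib-E$, and $E|_{X_0}=cH$.

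Over each node, $\bar Y$ has one ordinary double point, with equation $\sum a_ib_i=tt'$, and this point is not on $X_0$. Let $Y$ be the blow-up of these points. Let $W\subset Y$ be the strict transform of the $\bP^1$-bundle over $Z$ in $E$. It is regularly embedded of codimension $m$. Put
$$\gamma_0=[W]-\frac\kappa cH^{m-1}E .$$
Then $\fib\gamma_0=0$ and $\gamma_0|_{X_0}=\alpha$. Consequently $E\gamma_0=-X_0\gamma_0=(E-\fib)\alpha$. The classes $H\gamma_0$ and $E\alpha$ are the Gysin images of the pullbacks of $\delta$ and $\alpha|_D$ to $E$. So \eqref{relation} gives $H\gamma_0=\rho E\alpha$.

Put $\sigma=2(c+1)\rho$, which exceeds $1$ for large $c$, and set
$$\gamma=\gamma_0-\tfrac12\alpha,\qquad L=(c+1)H+(1+\sigma)\fib-E,\qquad S=(\sigma-1)X_0 .$$
The class $cH+\fib-E$ is globally generated and relatively ample, so $L$ is ample on $\bar Y$. We have $L+S=(c+1)H+2\sigma\fib-\sigma E$. Using $H\alpha=0$, we compute
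$$(L+S)\gamma=(c+1)\rho E\alpha-\sigma\fib\alpha-\sigma(E-\fib)\alpha+\tfrac\sigma2E\alpha=0 .$$
On $X_0$ we have $L=H$ and $\gamma=\alpha/2$, so $(L\gamma)|_S=0$. Lemma \ref{core} now gives
$$0=\int_YS\gamma^2=\frac{\sigma-1}4\int_X\alpha^2,$$
which is a contradiction. This proves Lemma \ref{HR}, and with it Lemma \ref{weighted} and Theorem \ref{main}.

\end{document}
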